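\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\Lsm}{L^{\mathrm{sm}}}
\newcommand{\Lbd}{L^{\mathrm{bd}}}
\newcommand{\Ltop}{L^{\mathrm{top}}}
\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}
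\newcommand{\sumf}{\sideset{}{^\flat}\sum}

\title{Non-vanishing of geodesic periods ordered by discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an even Hecke--Maa{\ss} cusp form for the modular group. We prove that a positive proportion of real quadratic fields, ordered by discriminant, have a closed geodesic on which the period of $f$ is non-zero. Equivalently, they have a class group character $\chi$ with $L(f\otimes\theta_\chi,1/2)\neq0$. When each field is counted with its number of genera the proportion is one hundred percent, and we evaluate the first moment over the genus characters of almost every individual field. The main new idea is to regard the central values $L(f\otimes\chi_{ab},1/2)$ as the edge weights of a sparse bipartite graph, and to prove that this graph is quasirandom.
\end{abstract}
\maketitle

\section{Introduction}

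Let $D>1$ be a fundamental discriminant, let $\Cl_D^+$ be the narrow class group of $\Q(\sqrt D)$, and let $J$ be the class of $(\sqrt D)$. Each class $A\in\Cl_D^+$ determines a closed geodesic $\mathcal C_A$ on the modular surface. Throughout, $f$ is an even Hecke--Maa{\ss} cusp form of weight $0$ and level $1$, with periods
$$\mathcal P_f(A):=\int_{\mathcal C_A}f(z)\frac{|dz|}{\Im z}.$$
For a character $\chi$ of $\Cl_D^+$ with $\chi(J)=1$, Popa's version \cite[Thm.\ 6.3.1]{Popa} of Waldspurger's formula reads
\begin{equation}\label{eq:popa}
L(f\otimes\theta_\chi,1/2)=\frac{c_f^+}{D^{1/2}}\Big|\sum_{A\in\Cl_D^+}\chi(A)\mathcal P_f(A)\Big|^2,\qquad c_f^+>0 .
\end{equation}
Since $\mathcal P_f(JA)=\mathcal P_f(A)$, some period is non-zero if and only if one of these central values is.

For imaginary quadratic fields, Michel--Venkatesh \cite{MV} evaluated the first moment of the corresponding central values by equidistribution, and deduced non-vanishing for all large $|D|$. The units obstruct this argument in the real case. Michel asked whether non-vanishing nevertheless holds when $|\Cl_D^+|\ge D^\delta$, see \cite[Question 1.1]{CN}. Constantinescu--Nordentoft \cite{CN} showed that $100\%$ of the periods are non-zero when geodesics are ordered by length. They deduced non-vanishing for a positive proportion of fields ordered by the size of the fundamental unit.

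That ordering sees only about $X^{1/2}$ of the discriminants up to $X$, namely those whose geodesics have length $O(\log D)$. In this paper we order fields by discriminant, as in \cite{MV}. A typical field is then expected to have only a few geodesics, each of length $D^{1/2+o(1)}$, and the methods available for short geodesics do not apply.

\subsection{Main results}
Recall that $\Cl_D^+$ is divided into $\mathfrak g(D)=2^{\omega(D)-1}$ genera, the cosets of the subgroup of squares. For a genus $G$ put $\mathcal P_f(G):=\sum_{A\in G}\mathcal P_f(A)$. Let $\PP_X$ be the probability measure on the fundamental discriminants $1<D\le X$ which gives $D$ a mass proportional to $\mathfrak g(D)$. In other words, we order genera by discriminant.

\begin{theorem}\label{thm:all}
Let $h(X)\to\infty$ arbitrarily slowly. Then
$$\PP_X\Big(h(X)^{-1}\le D^{-1/2}\sum_{G}|\mathcal P_f(G)|^2\le h(X)\Big)\to1,\qquad X\to\infty .$$
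In particular, $100\%$ of real quadratic fields, ordered by discriminant and counted with their number of genera, have a non-vanishing geodesic period.
\end{theorem}

If each field is counted once, we obtain a positive proportion.

\begin{theorem}\label{thm:pos}
There is $c=c(f)>0$ such that, for all large $X$, at least $cX$ fundamental discriminants $1<D\le X$ have a class $A\in\Cl_D^+$ with $\mathcal P_f(A)\ne0$. More precisely, for each of these $D$ there are at least $(\log D)^{1/8}$ characters $\chi$ of $\Cl_D^+$ with $\chi(J)=1$ and $L(f\otimes\theta_\chi,1/2)\ne0$.
\end{theorem}

The trivial character alone leads to the non-vanishing of the quadratic twists $L(f\otimes\chi_D,1/2)$. Moment methods give $X^{1-o(1)}$ non-zero twists \cite{PP}, and Li's second moment \cite{Li}, proved for holomorphic forms, gives $\gg X/\log X$. Algebraic methods such as those of \cite{OS} are not available for Maa{\ss} forms. We know of no earlier result which gives a set of $D$ of positive density for any Maa{\ss} form of level $1$.

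\subsubsection{The first moment of Rankin--Selberg $L$-values}
Theorem \ref{thm:all} comes from a real quadratic counterpart of the Michel--Venkatesh formula. Let $\mathcal M_f(D)$ be the average of $L(f\otimes\theta_\chi,1/2)$ over the characters with $\chi^2=1$ and $\chi(J)=1$. Let $\lambda(n)$ be the Hecke eigenvalues of $f$, and put
$$E_p(x):=\Big(1-\frac{\lambda(p)x}{\sqrt p}+\frac{x^2}p\Big)^{-1},\qquad
\mathfrak M_\xi(D):=4\prod_{p\le\xi}\frac12\sum_{x=\pm1}E_p(x)E_p(x\chi_D(p)).$$
Up to an absolutely convergent product and the factors at $p\mid D$, this is a partial Euler product of $L(\chi_D,1)L(\sym^2f\otimes\chi_D,1)L(\sym^2f,1)^2$.

\begin{theorem}\label{thm:moment}
For every $\tau>0$,
$$\lim_{\xi\to\infty}\limsup_{X\to\infty}\PP_X\big(|\mathcal M_f(D)-\mathfrak M_\xi(D)|>\tau\big)=0 .$$
Moreover, with $\PP_X$-probability tending to $1$, at least $(\log D)^{1/3}$ of the central values in $\mathcal M_f(D)$ are non-zero.
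\end{theorem}

\begin{remark}
We do not answer Michel's question for each individual field, and the fields with $|\Cl_D^+|\ge D^\delta$ are expected to have density zero. We also do not obtain $100\%$ without the weights $\mathfrak g(D)$. The parity assumption is necessary in Theorem \ref{thm:all}: for odd $f$ one has $\mathcal P_f(A^{-1})=-\mathcal P_f(A)$, so every $\mathcal P_f(G)$ vanishes.
\end{remark}

\begin{remark}
The arguments use only the properties of $f$ listed in Section \ref{sec:background}. The statements about $L$-values therefore also hold for holomorphic Hecke cusp forms of level $1$ and weight divisible by $4$.
\end{remark}

\subsection{Idea of proof}
A genus character corresponds to a factorization $D=d_1d_2$, and its central value is $L(d_1)L(d_2)$, where $L(d)=L(f\otimes\chi_d,1/2)$. We must therefore show that the set of non-vanishing twists has a large product set, without knowing that it has positive density.

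A typical $D$ has $(\log X)^{\log2}$ factorizations. We construct a set of non-vanishing twists of density about $(\log X)^{-9/32}$ among the divisors of such $D$, and we show that it is relatively dense in a pseudorandom set. Since $2\cdot\frac9{32}<\log2$, a second moment argument gives Theorem \ref{thm:pos}. The construction uses the truncated Euler products of Radziwi{\l\l}--Soundararajan \cite{RS} and Harper \cite{Harper}, and the Poisson summation method of \cite{Sound,SY,Li}. The use of a pseudorandom majorant follows Green--Tao \cite{GT}, see also \cite{CFZ}.

Under $\PP_X$ a typical $D$ has $(\log X)^{\log4}$ factorizations. The first moment of $L(d)$ lives on a set of density about $(\log X)^{-1/2}$, and $2\cdot\frac12<\log4$, so one can hope for an asymptotic formula. Two factorizations of $D$ form a four-cycle in the bipartite graph with edge weights $L(ab)$. Thus we need bilinear estimates for $L(ab)$ with arbitrary coefficients. Even a large sieve without any loss misses what is required by a factor $(\log X)^{(1-\log2)/2}$. We gain a factor $(\log X)^{-0.16}$, which is just enough, because $\sum\lambda(n)^2$ is carried by a sparse set of $n$. This feature of cusp forms goes back to \cite{EMS} and is the basis of Holowinsky's method \cite{Hol}. To use it we prove a quadratic large sieve with sieve weights.

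\subsection{Structure of the paper}
Section \ref{sec:background} fixes notation and recalls standard facts. Section \ref{sec:sieve} contains the large sieve inequalities. The majorant is constructed in Section \ref{sec:majorant}. In Section \ref{sec:graphs} we introduce the bipartite graphs and prove Theorem \ref{thm:pos}. The bilinear estimate is proved in Section \ref{sec:bilinear}, and Theorems \ref{thm:all} and \ref{thm:moment} in Section \ref{sec:moment}.

\section{Background}\label{sec:background}

\subsection{Notation}
From now on $X$ is a large power of $2$, and
$$\LL:=\log X,\qquad \ell:=\log\log X,\qquad z_0:=\exp(\ell^2).$$
The letters $C,c$ denote positive constants which depend at most on $f$ and may change from line to line. We fix a sufficiently small absolute constant $\eps>0$. A quantity is \emph{negligible} if it is $\ll z_0^{-c}$; this property survives multiplication by $\LL^C$. We write $n\sim N$ for $N\le n<2N$, and $\sum^\flat$ for a sum over squarefree integers.

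\subsection{Quadratic twists}
For odd squarefree $d\ge1$ put $\chi_d(n)=\leg nd$. Let $\DD$ be the set of such $d$ with $d\equiv1\pmod4$. Until Section \ref{sec:even} we consider only $D\in\DD$. The characters with $\chi^2=1$ and $\chi(J)=1$ correspond, up to order, to the pairs in
$$\Xi_D:=\{(d_1,d_2)\in\DD^2:d_1d_2=D\},\qquad \mathfrak g(D)\le|\Xi_D|\le2\mathfrak g(D).$$
For these, $L(f\otimes\theta_\chi,1/2)=L(d_1)L(d_2)$ with $L(d):=L(f\otimes\chi_d,1/2)$. One has $L(d)\ge0$ by \cite{Guo}. The root number is $+1$, so
\begin{equation}\label{eq:afe}
L(d)=\frac1{\pi i}\int_{(2)}L(f\otimes\chi_d,\tfrac12+z)\gamma(z)d^z\frac{dz}z ,
\end{equation}
where $\gamma$ is holomorphic for $\Re z>-\frac12$, decays exponentially in vertical strips, and $\gamma(0)=1$.

\subsection{Hecke eigenvalues}
Put $u_p:=\lambda(p)/\sqrt p$. The Satake parameters at $p$ have modulus at most $p^{7/64}$ \cite{Kim}. Hence $\lambda(n)\ll n^{1/9}$, and $\epsilon_p:=(|u_p|+p^{-1/2})^3$ is summable. Rankin--Selberg theory for $f$, $\sym^2f$ and $\sym^3f$ (see \cite{GJ,KS,WY}) shows that $\sum_p\lambda(p^2)/p$ converges, that $\sum_{p\le x}\lambda(p)^4\log p\ll x$, and that
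\begin{equation}\label{eq:mertens}
\sum_{p\le x}\frac{\lambda(p)^{2j}}p=C_j\log\log x+O(1),\qquad (C_0,C_1,C_2,C_3)=(1,1,2,5).
\end{equation}
By \cite[Thm.\ 01]{HT}, every multiplicative $\phi\ge0$ with $\phi(p)\ll1+\lambda(p)^4$ satisfies
\begin{equation}\label{eq:HT}
\sumf_{n\le x}\phi(n)\ll\frac x{\log x}\exp\Big(\sum_{p\le x}\frac{\phi(p)}p\Big).
\end{equation}

\subsection{Removing square factors}
Let $p_*$ be a large constant. Put $\lambda^\flat(n)=\lambda(n)$ if $n$ is squarefree with all prime factors $>p_*$, and $\lambda^\flat(n)=0$ otherwise. Fix a smooth $G\ge0$, supported in $[\frac12,2]$, with $\sum_NG(n/N)=1$ for $n\ge1$, where $N=1,2,4,\dots$. Put
$$S_{N,z}(d):=\sum_n\frac{\lambda^\flat(n)\chi_d(n)}{\sqrt n}\Big(\frac nN\Big)^{-z}G\Big(\frac nN\Big).$$

\begin{lemma}\label{lem:H}
For $d\in\DD$ and $\Re z>1$ we have $L(f\otimes\chi_d,\frac12+z)=H_z(d)\sum_NN^{-z}S_{N,z}(d)$, where
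$$H_z(d)=\zeta_f(z)\rho_z(d)\prod_pk_{p,z}(\chi_d(p)),\qquad \rho_z(d):=\prod_{p\mid d,\ p>p_*}\Big(1-\frac{\lambda(p^2)}{p^{1+2z}}\Big),$$
and $\zeta_f(z):=\prod_{p>p_*}(1-\lambda(p^2)p^{-1-2z})^{-1}$. All factors continue holomorphically to $\Re z\ge-\frac1{20}$, where $\zeta_f(z)\ll(1+|z|)^C$ and $k_{p,z}=1+O(p^{-6/5})$.

For $\Re z\ge-1/\ell$, the function $H_z$ is a linear combination of multiplicative functions which are $O(\ell^C)$ on $[1,4X]$, with coefficients of total size $\ll(1+|z|)^C$.
\end{lemma}
\begin{proof}
The factorization follows from
\begin{equation}\label{eq:cubic}
(1-\lambda(p)x+x^2)(1+\lambda(p)x)=1-\lambda(p^2)x^2+\lambda(p)x^3 .
\end{equation}
The function $\zeta_f(z)$ is $L(\sym^2f,1+2z)$ times an absolutely convergent product. For the last claim, write each $k_{p,z}(x)$, for $x\in\{0,\pm1\}$, as a combination of $1,x,x^2$. Then use $\sum_{p\mid d}|\lambda(p^2)|p^{-1+2/\ell}\ll\log\ell$, which follows by splitting the sum at $p=\LL^2$.
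\end{proof}

\section{The quadratic large sieve with sieve weights}\label{sec:sieve}

In this section $a=(a_n)$ is supported on odd squarefree $n\sim N$, and $S(m):=\sum_na_n\leg mn$.

\begin{theorem}\label{thm:LS}
For $M,N\ge1$ we have $\sum^\flat_{m\sim M}|S(m)|^2\ll(M+N)\|a\|^2$.
\end{theorem}

By duality the same bound holds with the roles of $m$ and $n$ exchanged. With an extra factor $(MN)^{o(1)}$ this is due to Heath-Brown \cite{HB}, and that factor was recently removed in \cite{QLS}. We give a complete proof, because we need the underlying identity for the following refinement. Let $b$ be multiplicative with $b(p)=3+3\lambda(p)^2$.

\begin{proposition}\label{prop:WLS}
Let $R\ge z_0$. Let $\upsilon_e$ be real numbers supported on squarefree $e\le R$ without prime factors $\le z_0$. Assume that $|\upsilon_e|\le b(e)$, that $\sum_e\upsilon_e/e\ll1$, and that $\Upsilon(m):=\sum_{e\mid m}\upsilon_e\ge0$ for all $m$. If $NR^2\le M\le X^2$, then
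$$\sumf_{m\sim M}\Upsilon(m)|S(m)|^2\ll M\|a\|^2 .$$
\end{proposition}

Splitting $a$ into boundedly many pieces, we may assume that it is supported on one class modulo $4$ and on $N\le n\le Ne^{\varrho}$, where $\varrho$ is a small absolute constant.

\subsection{A positive kernel}
For $p$ odd let $\psi_p(m):=1-\one_{p\mid m}+p\one_{p^2\mid m}$. This function is fixed by the unitary Fourier transform modulo $p^2$. For $n_1,n_2$ in the range of $a$, with $g=(n_1,n_2)$, put
$$\Gamma_m(n_1,n_2):=\Big(\frac m{n_1n_2/g^2}\Big)\prod_{p\mid g}\psi_p(m).$$
Since $n_1n_2/g^2\equiv1\pmod4$, this is an even function of $m$ which is fixed by the unitary Fourier transform modulo $n_1n_2$. Also $\Gamma_0(n_1,n_2)=n_1\one_{n_1=n_2}$.

Write $m=m_0k^2\ge1$ with $m_0$ squarefree. Then $\Gamma_m(n_1,n_2)$ is the product over $p$ of the $(v_p(n_1),v_p(n_2))$-entries of
$$\mathsf A=\begin{pmatrix}1&x\\x&x^2\end{pmatrix}\ \text{ if }p\nmid k,\qquad
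\mathsf B=\begin{pmatrix}1&0\\0&p\end{pmatrix}\ \text{ if }p\mid k,\qquad x=\leg{m_0}p .$$
At $p=2$ only the $(0,0)$-entry occurs. Define $\Pi_m(n_1,n_2)$ in the same way from the matrices $\mathsf C_{v_p(k)}$, where
$$\mathsf C_0=\mathsf A,\qquad \mathsf C_j=p^{1-j}\big(\mathsf B-(1-\tfrac1p)\mathsf A\big)\quad(j\ge1).$$
The matrix $\mathsf C_1$ has positive diagonal and determinant $1/p$ or $1$. Hence every $\Pi_m$ is a positive semi-definite kernel. We write $\Pi_m[a]$ for its Hermitian form; for squarefree $m$ it equals $|S(m)|^2$. The identity $\mathsf A+\frac T{1-T}\mathsf B=\frac{1-T/p}{1-T}\sum_j\mathsf C_jT^j$ gives
\begin{equation}\label{eq:GammaPi}
\Gamma_m=\sum_{h^2\mid m}\frac{\varphi(h)}h\,\Pi_{m/h^2}.
\end{equation}

The function $W(x)=(4\pi x^2-1)e^{-\pi x^2}$ satisfies $\widehat W=-W$ and $W(0)=-1$. Put $\Theta_0(y):=\sum_{h\ge1}\frac{\varphi(h)}hW(yh^2)$. Poisson summation for $\sum_{m\in\Z}\Gamma_mW(m/M)$ and \eqref{eq:GammaPi} give, for every $M>0$,
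\begin{equation}\label{eq:poisson0}
\sum_{m\ge1}\Pi_m(n_1,n_2)\Big[\Theta_0\Big(\frac mM\Big)+\frac M{\sqrt{n_1n_2}}\Theta_0\Big(\frac{mM}{n_1n_2}\Big)\Big]=\frac{M+n_1}2\one_{n_1=n_2}.
\end{equation}
The original and the dual sum appear here with the same sign. It remains to make the weight positive.

\begin{lemma}\label{lem:Theta}
There are $c_0>0$ and a function $\Theta$ with
$$\Theta(y)\asymp\frac{\min(1,1/y)}{(1+|\log y|)^4},\qquad (y\partial_y)^j\Theta(y)\ll\Theta(y)\quad(j=1,2),$$
such that \eqref{eq:poisson0} holds with $\Theta$ in place of $\Theta_0$ and $c_0(M+n_1)$ in place of $(M+n_1)/2$.
\end{lemma}
\begin{proof}
The Mellin transform of $\Theta_0$ is
$$\widetilde\Theta_0(w)=(w-\tfrac12)\pi^{-w/2}\Gamma(w/2)\frac{\zeta(2w)}{\zeta(2w+1)} .$$
It is holomorphic on $\Re w\ge0$ and positive on $[0,1]$. By the classical bounds for $1/\zeta$, it is a Schwartz function on $\Re w=0$. So $\theta_0(v):=\Theta_0(e^v)$ is a Schwartz function. It decays doubly exponentially, with its derivatives, as $v\to+\infty$.

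For $T\ge1$ put $h(v):=(1+e^{v/T})^{-T}(1+v^2/T^2)^{-2}$, and define $\Theta(e^u):=(\theta_0*h)(u)$. We have $h(-v)=e^vh(v)$. Replacing $M$ by $Me^v$ in \eqref{eq:poisson0} and integrating against $h(v)$ therefore gives the required identity, with $c_0=\frac12\int h$. Everything converges absolutely, as $\Pi_m(n_1,n_2)$ is bounded in $m$.

Next, $h(u-v)/h(u)\ll(1+e^v)(1+v^2)^2$ uniformly in $T$. Put $w(u)=(1+e^{-u/T})^{-1}\in(0,1)$. For fixed $v$, the difference $h(u-v)/h(u)-e^{w(u)v}$ tends to $0$ as $T\to\infty$, uniformly in $u$. Hence $\Theta(e^u)=h(u)(\widetilde\Theta_0(w(u))+o(1))$, and we fix $T$ large. The derivative bounds follow by differentiating $\theta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
Put $x=\log(n_1n_2/N^2)\in[0,2\varrho]$ and $\Pi_m^y:=e^{-x/2}\Theta(e^{-x}y)\Pi_m$. Define
$$\QQ_M(a):=\sum_m\Theta(m/M)\Pi_m[a],\qquad \QQ^*_M(a):=\sum_m\Pi_m^{m/M}[a].$$
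With $M^*=N^2/M$, Lemma \ref{lem:Theta} says that
\begin{equation}\label{eq:identity}
\QQ_M(a)+\frac MN\QQ^*_{M^*}(a)=c_0\sum_n(M+n)|a_n|^2 .
\end{equation}
Cutting off smoothly at $|x|\ll\varrho$ and applying Fourier inversion, we may write
\begin{equation}\label{eq:separate}
e^{-x/2}\Theta(e^{-x}y)=\Theta(y)\Big(1+\int k_y(t)e^{itx}dt\Big),\qquad |k_y(t)|\le\frac{C\varrho^2}{1+\varrho^2t^2}.
\end{equation}
The factor $e^{itx}$ only twists $a_n$ by $(n/N)^{\pm it}$. Let $\|\QQ_{M}\|$ be the maximum of $\QQ_M$ on unit vectors with the given range. By Cauchy--Schwarz, $|\QQ^*_{M^*}(a)-\QQ_{M^*}(a)|\le\frac12\|\QQ_{M^*}\|\|a\|^2$ if $\varrho$ is small. Now apply \eqref{eq:identity} to a maximizer of $\QQ_{M^*}$, and drop the term $\QQ_M(a)\ge0$. This gives $\|\QQ_{M^*}\|\ll N+M^*$. As $M^*$ is arbitrary,
\begin{equation}\label{eq:Qbound}
\QQ_M(a)\ll(M+N)\|a\|^2\qquad(M>0),
\end{equation}
which contains the theorem.
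\end{proof}

\subsection{Proof of Proposition \ref{prop:WLS}}
Let $\|a\|=1$ and put $a^e_n:=a_n\leg en$. The local matrices show that, for $p\nmid m$,
\begin{equation}\label{eq:local}
\Pi_{pm}[a]=\Pi_m[a^p],\qquad \Pi_{p^jm}[a^p]=p^{-\lfloor j/2\rfloor}\Pi_m[a^{p^{j+1}}].
\end{equation}
The same holds for $\Pi^y$. By \eqref{eq:separate} and Cauchy--Schwarz, any part of the sum defining $\QQ^*_M$ is bounded by an average of the same part of $\QQ_M$ at twisted vectors. We use this without further comment.

Below, $e$ is always squarefree, at most $R$, and free of primes $\le z_0$. We have $\sum_eb(e)/e\ll\LL^C$. Since $b(p)\ll p^{1/4}$,
\begin{equation}\label{eq:share}
\sum_{(e,j)>1}\frac{b(e)}e\quad\text{is negligible whenever }\log j\le z_0^{1/2}.
\end{equation}
For $M'\le N$, the terms of $\QQ_{M'}$ with $\log m>z_0^{1/2}$ contribute $O(N/z_0)$, by \eqref{eq:Qbound} and the decay of $\Theta$. So the restriction in \eqref{eq:share} will be harmless.

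Put $\mathcal A_e:=\sum_{(m,e)=1}\Theta(em/M)\Pi_{em}[a]$. Then
$$\sum_e\upsilon_e\mathcal A_e=\sum_m\Upsilon\Big(\prod_{p\| m}p\Big)\Theta(m/M)\Pi_m[a],$$
and by positivity it suffices to show that this is $O(M)$. By \eqref{eq:local} and \eqref{eq:Qbound},
$$\mathcal A_e=\QQ_{M/e}(a^e)+O\Big(\LL\Big(\frac M{ez_0}+N\Big)\Big).$$
We apply \eqref{eq:identity} with $M/e$ in place of $M$, and obtain
$$\sum_e\upsilon_e\mathcal A_e=c_0M\sum_e\frac{\upsilon_e}e\|a^e\|^2-\frac MN\sum_e\frac{\upsilon_e}e\QQ^*_{eM^*}(a^e)+O(M).$$
The first sum is $O(1)$ by \eqref{eq:share}. We must show that the second is $O(N)$.

Write the summation variable in $\QQ^*_{eM^*}$ as $e'm$, with $e'\mid e^\infty$ and $(m,e)=1$. Write $e=qe_1$ with $e_1=(e,e')$. Let $g(e')^2$ be the largest square dividing $e'$. There are three cases.

\emph{Case $q>1$.} By \eqref{eq:local} the term is $g(e')^{-1}\Pi_j^{j/M'}[a^{e_1e'}]$, where $j=qm$ and $M'=q^2M^*e_1/e'\le N$. Fix $e_1$, $e'$ and a dyadic range of $q$. A given $j$ then receives the weight $\sum_{q\mid j,\,q>1}b(q)/q$, which is negligible by \eqref{eq:share}. We apply \eqref{eq:Qbound}. The remaining sums cost a factor $\LL^C$, so the total is $o(N)$.

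\emph{Case $q=1$, $e'\ne e$.} For each $e$ these terms contribute $\ll N\sum_{e'}g(e')^{-1}\ll N\LL/z_0$. Again the total is $o(N)$.

\emph{Case $e'=e$.} These terms give $\sum_{(m,e)=1}\Pi_m^{m/M^*}[a\one_{(n,e)=1}]$. By \eqref{eq:share} and Cauchy--Schwarz, both coprimality conditions can be removed at a total cost $o(N)$. What remains is $\QQ^*_{M^*}(a)\sum_e\upsilon_e/e\ll N$. \qed

\subsection{Second moments}
Theorem \ref{thm:LS} and \eqref{eq:HT} give
\begin{equation}\label{eq:SN}
\sumf_{d\asymp X,\ d\text{ odd}}|S_{N,z}(d)|^2\ll X+N\qquad(|\Re z|\le2).
\end{equation}
Let $\chi_{(k)}$ be the primitive character attached to $\Q(\sqrt k)$. We also have
\begin{equation}\label{eq:second}
\sumf_{0<|k|\le x}|L(f\otimes\chi_{(k)},\tfrac12+z)|^2\ll x\big((1+|z|)\log2x\big)^C\qquad(0\le\Re z\le\tfrac12).
\end{equation}
Indeed, \eqref{eq:cubic} shows that $\lambda=\lambda^\flat*\lambda'$ with $\sum_{n\le x}|\lambda'(n)|n^{-1/2}\ll(\log2x)^C$. We insert this in the approximate functional equation \cite[Thm.\ 5.3]{IK}, separate the variables by Mellin inversion, and apply Theorem \ref{thm:LS} to each dyadic piece.

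\section{A majorant for the central values}\label{sec:majorant}

\subsection{Twisted moments}
Let $\x(p)$ be independent random variables. For odd $p$, let $\x(p)=0$ with probability $1/(p+1)$. Otherwise, and always for $p=2$, let $\x(p)$ be a uniform sign. Extend $\x$ completely multiplicatively. The next lemma follows the method of \cite{SY,Li}. We include the proof because we need Maa{\ss} forms and only logarithmic losses.

\begin{lemma}\label{lem:poisson}
Let $N_1,N_2\gg1$ with $\Delta:=X^2/N_1N_2\ge1$. Let $\Psi$ be supported in $[\frac12,3]^3$, with derivatives of each order $O(1)$, and put $\Psi_{\mathbf n}(x)=\Psi(x/X,n_1/N_1,n_2/N_2)$. For $1\le m\le X$,
\begin{multline*}
\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)}{\sqrt{n_1n_2}}\Big(\sum_{d\in\DD}\chi_d(mn_1n_2)\Psi_{\mathbf n}(d)-\frac2{\pi^2}\E[\x(mn_1n_2)]\int\Psi_{\mathbf n}(x)dx\Big)\\
\ll(m\LL)^CX\Delta^{-1/5}.
\end{multline*}
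\end{lemma}
\begin{proof}
Fix the class of $d$ modulo $8$. Since $\sum_j|\lambda(2^j)|2^{-j/2}<\infty$, we may assume that $n=mn_1n_2$ is odd, so that $\chi_d(n)=\leg dn$. Insert $\mu^2(d)=\sum_{a^2\mid d}\mu(a)$ and split at $a=A:=\Delta^{1/4}$.

For $a>A$, write $d=d_0(ad_1)^2$ with $d_0$ squarefree. By Mellin inversion the sums over $n_1,n_2$ become integrals of two values of $L(f\otimes\chi_{d_0},\cdot)$ on the critical line. The missing Euler factors cost $O((ad_1)^{1/10})$. By \eqref{eq:second} these terms contribute $\ll X\LL^CA^{-9/10}$.

For $a\le A$ with $(a,2n)=1$, apply Poisson summation to $d/a^2$ modulo $8n$. The zero frequency gives the main term. Completing its sum over $a$ costs $O((m\LL)^CX/A)$.

A frequency $k\ne0$ carries the factor $XG_k(n)/(8a^2n)$ and a bounded function of $k,n$ modulo $8$. Here $G_k$ is the multiplicative Gau{\ss} sum of \cite[Lemma 2.3]{Sound}. Expanding in characters modulo $8$ replaces $k$ by one of $\pm k,\pm2k$. The accompanying weight is smooth in $n_i/N_i$, with derivatives $\ll(1+|k|/K_a)^{-10}$, where $K_a=a^2mN_1N_2/X$. By Mellin inversion we must bound $(N_1N_2)^{-1/2}$ times
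$$\mathcal Z:=\sum_{(n_1n_2,2a)=1}\frac{\lambda(n_1)\lambda(n_2)}{n_1^{z_1}n_2^{z_2}}\frac{G_k(mn_1n_2)}{mn_1n_2},$$
continued to $\Re z_i=1/\LL$.

If $p^\alpha\|k$, then $|G_k(p^\beta)|\le p^\beta$ for $\beta\le\alpha$, $|G_k(p^{\alpha+1})|\le p^{\alpha+1/2}$, and $G_k(p^\beta)=0$ for $\beta\ge\alpha+2$. Moreover $G_k(p)=\leg kp\sqrt p$. Write $k=k_1k_2^2$ with $k_1$ squarefree, and divide $\mathcal Z$ by $\prod_iL(f\otimes\chi_{(k_1)},\frac12+z_i)$. The Euler factor of the quotient is
\begin{itemize}
\item $1+O((1+\lambda(p)^2)p^{-1-2/\LL})$ if $p\nmid2amk_2$;
\item $O(1)$ if $p\mid2a$;
\item $O((\alpha+2)^4p^{7\alpha/64})$ otherwise.
\end{itemize}
So the quotient is $\ll(m\LL)^Ca^{1/10}k_2^{1/2}$. By \eqref{eq:second}, the non-zero frequencies contribute
$$\ll(m\LL)^C\sum_{a\le A}\frac{a^{1/10}XK_a}{a^2\sqrt{N_1N_2}}\ll(m\LL)^CX\Delta^{-1/2}A^{11/10}.\qedhere$$
\end{proof}

Let $\Phi\ge0$ be a fixed non-zero smooth function supported in $[\frac12,3]$. We apply the lemma to \eqref{eq:afe} with $n_2=1$. In the main term we move the contour to $\Re z=-\frac1{10}$, which is possible because the Dirichlet series is $L(\sym^2f,1+2z)$ times an absolutely convergent product. This gives
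\begin{equation}\label{eq:first}
\sum_{d\in\DD}\Phi\Big(\frac dX\Big)L(d)\chi_d(m)=\frac{4X}{\pi^2}\widehat\Phi(0)\prod_p\E\big[\x(p)^{v_p(m)}E_p(\x(p))\big]+O(m^CX^{19/20}).
\end{equation}

\subsection{Short Euler products}
Let $K$ be a large integer with $K\le\ell$. Implied constants in this subsection do not depend on $K$. Put $y_i:=\exp(e^{-i}\LL/K^2)$, and let $I$ be the largest index with $y_I\ge z_0^2$. Thus $I=\ell-O(\log\ell)$, and $v:=\log\log y_I$ satisfies $e^v\asymp\ell^2$. We use the blocks $\mathcal I_i=(y_{i+1},y_i]$ for $0\le i<I$, and $\mathcal I_I=[2,y_I]$. Define
$$P_i(d):=\sum_{p\in\mathcal I_i}u_p\chi_d(p),\qquad \omega_i(d):=\sum_{p\in\mathcal I_i}(1-\chi_d(p^2)).$$
Let $\mathcal T$ be the set of $d\in\DD$ with $|P_i|,\omega_i\le K+i$ for all $i$.

A \emph{weight} is a function $g=\prod_{i\le I}\exp(t_iP_i+t_i'\omega_i)$ with real $|t_i|,|t_i'|\le2$. Let $\tilde g$ be obtained by replacing the $i$-th exponential by its Taylor polynomial of degree $r_i=40(K+i)$. As $r_i$ is even, $\tilde g>0$. On $\mathcal T$ the $i$-th factor has relative error at most $e^{-r_i}$, so $\tilde g\asymp g$ there.

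Suppose that $g$ involves only blocks $i\ge i_0$. Then $\tilde g$ is a linear combination of functions $\chi_d(m)$. Both the largest $m$ and the sum of the absolute values of the coefficients are at most
\begin{equation}\label{eq:length}
\exp\big(C(1+i_0)e^{-i_0}\LL/K\big).
\end{equation}
For $r=1,2$ we put
$$\mathcal V_r(g):=\exp\sum_i\sum_{p\in\mathcal I_i}\Big(\big(\tfrac12t_i^2+rt_i\big)u_p^2+\frac{e^{t_i'}-1}p\Big).$$

The second moment of $L$ cannot be computed against such weights. We therefore cut $L$ into pieces, and treat each piece with as many blocks as its length allows. Fix a smooth $\psi$ with $\psi(x)=0$ for $x\le1$ and $\psi(x)=1$ for $x\ge2$. Put $Y_j:=e^{-j}\LL$ and $i(j):=j+\lceil2\log(1+j)\rceil$. Let $j_1$ be the largest $j$ with $i(j)\le I$, so that $\ell^2\le Y_{j_1}\le\ell^C$. Define
$$L_j(d):=2\sum_n\frac{\lambda(n)\chi_d(n)}{\sqrt n}\Big[\psi\Big(\frac{\log(X/n)}{Y_j}\Big)-\psi\Big(\frac{\log(X/n)}{Y_{j-1}}\Big)\Big],\qquad \Ltop:=L-\sum_{j=1}^{j_1}L_j .$$

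\begin{lemma}\label{lem:moments}
Let $g$ be a weight. With sums taken over $d\in\DD$, the following hold.
\begin{enumerate}
\item[(a)] $\sum\Phi(d/X)L(d)\tilde g(d)\asymp X\mathcal V_1(g)$. The terms with $d\notin\mathcal T$ contribute a proportion $O(2^{-K/4})$.
\item[(b)] If $1\le j\le j_1$ and $g$ involves only blocks $i\ge i(j)$, then
$$\sum\Phi(d/X)L_j(d)^2\tilde g(d)\ll jY_jX\mathcal V_2(g).$$
\item[(c)] $\sum\Phi(d/X)\Ltop(d)^2\ll X\ell^C$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:length}, \eqref{eq:first} and Lemma \ref{lem:poisson}, we may replace $\chi_d$ by $\x$ in (a) and (b). In (b), for instance, the error is $\ll X\LL^C\exp(CY_j/K-2Y_j/5)$, which is $X$ times a negligible quantity.

In the random model the blocks are independent. For bounded $t$ and $\Re z\ge0$, each of
$$e^{tP_i},\qquad e^{t\omega_i},\qquad \prod_{p\in\mathcal I_i}|E_p(\x(p)p^{-z})|^t$$
has expectation $\ll(2+i)^C$. The Taylor polynomial of degree $r$ differs from $e^x$ by at most $2^{-r}e^{2|x|}$. So by H\"older's inequality, replacing $\tilde g$ by $g$ changes the factor of the $i$-th block by $O((2+i)^C2^{-r_i})$. The estimates below for that factor are $\gg(2+i)^{-C}$, so this replacement is harmless.

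(a) The local factor at $p\in\mathcal I_i$ is positive and equals
$$1+\big(\tfrac12t_i^2+t_i\big)u_p^2+\frac{e^{t_i'}-1+\lambda(p^2)}p+O(\epsilon_p).$$
For $p>y_0$ the same holds with $t_i=t_i'=0$. This gives the first claim. For the second, use $L\tilde g\ge0$ and majorize the indicator of $d\notin\mathcal T$ by
$$\sum_i\Big(\frac{P_i}{K+i}\Big)^{2r}+\sum_i\Big(\frac{\omega_i}{K+i}\Big)^{2r},\qquad r=\Big\lfloor\frac{K+i}8\Big\rfloor .$$
These polynomials also satisfy \eqref{eq:length}. Since $x^{4r}\le(4r)!\,e^{|x|}$, Cauchy--Schwarz in the $i$-th block shows that the $i$-th terms contribute a proportion $\ll(2+i)^C2^{-(K+i)/4}$.

(b) On $\Re z=1/\LL$, the Mellin transform of the cutoff in $L_j$ is $\ll_AY_j(1+Y_j|z|)^{-A}$. With two such variables $z_1,z_2$, the local factor is
$$1+\Big(\frac{t_i^2}2+\frac{t_i}{p^{z_1}}+\frac{t_i}{p^{z_2}}+\frac1{p^{z_1+z_2}}\Big)u_p^2+\frac{e^{t_i'}-1}p+\frac{\lambda(p^2)}{p^{1+2z_1}}+\frac{\lambda(p^2)}{p^{1+2z_2}}+O(\epsilon_p).$$
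The terms not involving $t_i,t_i'$ produce $\zeta(1+z_1+z_2)$ and three values of $L(\sym^2f,\cdot)$. The other terms occur only for $\log p\le Y_j$, and by \eqref{eq:mertens},
$$\sum_{\log p\le Y_j}u_p^2|p^{-z}-1|\ll\log(2+Y_j|z|).$$
So the Euler product is $\ll\mathcal V_2(g)(2+Y_j|z_1|+Y_j|z_2|)^C/|z_1+z_2|$. Integration gives the factor $Y_j\log(2+\LL/Y_j)\ll jY_j$.

(c) Put $Y=Y_{j_1}$. The function $\Ltop$ is given by \eqref{eq:afe} with $\gamma(z)d^z$ replaced by
$$\gamma(z)d^z-X^z\int\psi'(x)e^{-Yzx}dx,$$
which vanishes at $z=0$. Insert Lemma \ref{lem:H}, and for $N<X$ move the contour to $\Re z=-1/Y$. By \eqref{eq:SN}, the root mean square of $\Ltop$ is $\ll\ell^C\sum_N\min((N/X)^{1/Y},X/N)\ll\ell^C$.
\end{proof}

\subsection{The majorant}
We use two sets of parameters, one for Theorem \ref{thm:pos} and one for Theorem \ref{thm:moment}:
\begin{itemize}
\item[(I)] $(s,\kappa,\iota)=(\frac12,\frac34,1)$, and $K$ is a sufficiently large constant;
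\item[(II)] $(s,\kappa,\iota)=(1,1,0)$, and $K=\lceil\eta\ell\rceil$, where $\eta>0$ is small and fixed.
\end{itemize}
The constants $C$ below are independent of $K$ and $\eta$. Put $U_i:=\sum_{i'<i}P_{i'}$ and $\Omega_i:=\sum_{i'<i}\omega_{i'}$. The majorant is
$$w:=\exp\big(\kappa U_I-\tfrac12\kappa^2I\big).$$
It is a constant multiple of a weight, and $\tilde w$ denotes its truncation.

\begin{proposition}\label{prop:Z}
In both cases there is a function $Z\ge0$ on $\DD\cap[X,2X)$, vanishing wherever $L$ vanishes, with the following properties.
\begin{enumerate}
\item[(i)] $Z\le e^{CK}\tilde w$ and $\sum_ds^{\omega(d)}Z(d)\le e^{CK}X\LL^{s-1}$.
\item[(ii)] If $Z(d)\ne0$, then $Z(d)\le e^{CK}\LL^{\kappa^2/2+\eps}$ and $\omega(d)\ge(s-2\eps)\ell-K$. Moreover $d$ has at most $\eps\ell+K$ prime factors $\le z_0^2$.
\item[(iii)] In case \textup{(II)}, $Z\le L$ and $\sum_{d\sim X}(L(d)-Z(d))\ll X\LL^{-\eps\eta}$.
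\item[(iv)] In case \textup{(I)}, for powers of two $X_1,X_2\in[X^{1/3},X]$,
$$\sum_{\substack{d_1\sim X_1,\ d_2\sim X_2\\(d_1,d_2)=1}}2^{-\omega(d_1d_2)}Z(d_1)Z(d_2)\gg\frac{X_1X_2}\LL .$$
\end{enumerate}
\end{proposition}
In (iv) and in later sections, we regard $Z$ as defined on all of $\DD$, one dyadic interval at a time, with $Z(d)=0$ for small $d$.

\begin{proof}
Put $\sigma:=s^{\Omega_I+\omega_I}$ and $g_0:=\sigma\exp((\kappa-1)U_I-\iota P_I)$, and define
$$Z_0:=L\exp\big((\kappa-1)U_I-\iota P_I+\tfrac12(1-\kappa^2)I+\tfrac12\iota v\big).$$
In case (II), $Z_0=L$. Let $\nu$ be the probability measure on $\DD$ proportional to $\Phi(d/X)L(d)\tilde g_0(d)$. By Lemma \ref{lem:moments}(a) and \eqref{eq:mertens},
\begin{equation}\label{eq:nu}
\nu(d)\asymp\frac{\Phi(d/X)Z_0(d)\sigma(d)}{X(\log y_0)^{s-1}}\qquad(d\in\mathcal T).
\end{equation}

Let $\mathcal G$ be the set of $d\in\mathcal T$ satisfying $|P_I|,\omega_I\le\eps I+K$ and
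$$|U_i-\kappa i|\le\eps i+K,\qquad \Omega_i\ge(s-\eps)i-K\qquad(i\le I).$$
Apply Lemma \ref{lem:moments}(a) to $g_0e^{\pm\eps U_i}$ and to $g_0e^{-\eps\Omega_i}$. This gives
$$\int_{\mathcal T}e^{\pm\eps(U_i-\kappa i)}d\nu\ll e^{\eps^2i/2},\qquad \int_{\mathcal T}e^{-\eps(\Omega_i-si)}d\nu\ll e^{\eps^2i/2}.$$
Likewise $e^{\pm\eps P_I}$ and $e^{\eps\omega_I}$ have integrals $\ll\ell^C$. By Markov's inequality, $\nu(\mathcal G)=1-O(e^{-\eps K})$.

The main claim is that
\begin{equation}\label{eq:UI}
\int_{\mathcal G}\frac{Z_0}w\,d\nu\ll e^{CK}.
\end{equation}
By \eqref{eq:nu}, the left side is $\asymp\mathcal S(L)$, where
$$\mathcal S(F):=\frac{e^{(1-\kappa^2/2)I+\iota v}}{X(\log y_0)^{s-1}}\sum_{d\in\mathcal G}\Phi(d/X)F(d)^2\sigma e^{(\kappa-2)U_I-2\iota P_I}.$$
Consider $F=L_j$ and put $i=i(j)$. On $\mathcal G$, the blocks before $i$ contribute
$$s^{\Omega_i}e^{(\kappa-2)U_i}\le e^{3K}\exp\big((\kappa^2-2\kappa+s\log s+3\eps)i\big).$$
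The remaining blocks form a weight $g$ with
$$\mathcal V_2(g)\asymp(\log y_0)^{s-1}\exp\big((1-s)i+(\tfrac12\kappa^2-2)(I-i)-2\iota v\big).$$
Also $Y_j\ll K^2j^2e^{I-i+v}$. In Lemma \ref{lem:moments}(b) the powers of $e^I$ now cancel, and we obtain
$$\mathcal S(L_j)\ll e^{CK+(1-\iota)v}j^3e^{-(\beta-3\eps)j},\qquad \beta:=2\kappa-1-\tfrac12\kappa^2-(1-s+s\log s).$$
Here $\beta>0.06$ in case (I). In case (II) we have $\beta=\frac12$ and $v\le K$. For $F=\Ltop$ we bound all blocks pointwise on $\mathcal G$ and use Lemma \ref{lem:moments}(c). This gives $\mathcal S(\Ltop)\ll e^{CK}\ell^Ce^{-(\beta-5\eps)I}$. Minkowski's inequality proves \eqref{eq:UI}.

With $C$ as in \eqref{eq:UI}, let $\mathcal G'=\{d\in\mathcal G:Z_0\le e^{(C+1)K}w\}$. Then $\nu(\mathcal G')=1-O_\Phi(e^{-\eps K})$. We put $Z:=Z_0\one_{\mathcal G'}$. Properties (i)--(iii) follow on taking $\Phi\ge1$ on $[1,2]$.

For (iv), take $\Phi$ supported in $(1,2)$. We repeat the proof of Lemma \ref{lem:moments}(a) with extra factors $\one_{p\mid d}=1-\chi_d(p^2)$ in the last block. As $X\to\infty$, the events $p\mid d$ for finitely many fixed $p$ become independent under $\nu$. Their limiting probabilities $\pi_p$ do not depend on $K$, and satisfy $\pi_p<1$ and $\pi_p\ll1/p$. Using H\"older's inequality for the truncation error, we also get $\nu(p\mid d)\ll p^{-3/4}$ for $p\le z_0^2$. Finally $\nu(d)\ll\LL/X$ on $\mathcal G'$, so larger common prime factors contribute a negligible amount.

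Now choose $d_1,d_2$ independently from the measures attached to $X_1,X_2$. They are coprime and both lie in the support of $Z$ with probability at least
$$\prod_p(1-\pi_p^2)-O(e^{-\eps K})-o(1).$$
We fix $K$ so that this is $\gg1$. Since $2^{-\omega(d)}\gg_K\sigma(d)$, (iv) follows from \eqref{eq:nu}.
\end{proof}

\section{Bipartite graphs on factorizations}\label{sec:graphs}

\subsection{Box norms}
Put $\vartheta:=s/2$. For a power of two $A$, give each odd squarefree $a\sim A$ the mass $\vartheta^{\omega(a)}$. The total mass is $m(A)\asymp A(\log2A)^{\vartheta-1}$. A \emph{box} at scale $X$ is a pair $\BB=(A,B)$ with $AB=X$. It carries the product probability measure on pairs $(a,b)$.

We choose a box at random, with probability proportional to $m(A)m(B)$. These numbers have sum $\asymp X\LL^{s-1}$. A function $F$ on $\DD$, or on the odd squarefree integers, is extended by zero and viewed as the kernel $(a,b)\mapsto F(ab)$. Averaging over boxes and pairs, we have
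\begin{equation}\label{eq:push}
\E|F(ab)|\ll\frac1{X\LL^{s-1}}\sum_{X\le d<4X}s^{\omega(d)}|F(d)|.
\end{equation}
In a single box the same holds with a loss of $\LL^C$.

Let $\|F\|_\BB$ be the Schatten $4$-norm of the integral operator with kernel $F$. For real kernels, $\|F\|_\BB^4=[F,F,F,F]_\BB$ is a weighted count of four-cycles, where
$$[F_1,F_2,F_3,F_4]_\BB:=\E_{a,a',b,b'}F_1(a,b)F_2(a,b')F_3(a',b)F_4(a',b').$$
We use the standard inequalities
$$|[F_1,F_2,F_3,F_4]_\BB|\le\prod_i\|F_i\|_\BB,\qquad \|F\|_\BB^2\le\|F\|_{\mathrm{op}}\|F\|_{L^2(\BB)}\le\|F\|^2_{L^2(\BB)}.$$
If $|F|\le F'$, then $\|F\|_\BB\le\|F'\|_\BB$. Multiplying by $\alpha(a)\beta(b)$ costs at most $\|\alpha\|_\infty\|\beta\|_\infty$. In particular, the condition $ab\equiv1\pmod4$ is harmless. We put
$$\|F\|_X^2:=\E_\BB\|F\|_\BB^2 .$$

\begin{lemma}\label{lem:cycle}
For real functions $F_1,F_2$ on the odd squarefree integers,
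$$\sumf_{X\le D<4X}\vartheta^{\omega(D)}(F_1*F_2)(D)^2\ll X\sum_{X_1X_2\asymp X}(\log2X_1\log2X_2)^{s-1}\|F_1\|^2_{X_1}\|F_2\|^2_{X_2},$$
where $X_1,X_2$ run through powers of two.
\end{lemma}
\begin{proof}
Let $\phi\ge\one_{[1,4]}$ be smooth with compact support in $(0,\infty)$. Consider the sum over odd squarefree $a_i$
$$\sum_{a_1,\dots,a_4}\phi\Big(\frac{a_1a_2a_3a_4}X\Big)\prod_i\vartheta^{\omega(a_i)}\,F_1(a_1a_2)F_2(a_3a_4)F_1(a_1a_3)F_2(a_2a_4).$$
In a non-zero term, a prime divides at most one $a_i$, or exactly $a_1$ and $a_4$, or exactly $a_2$ and $a_3$. Hence the sum equals $\sum_D\phi(D/X)\varpi(D)(F_1*F_2)(D)^2$, where $\varpi$ is multiplicative with $\varpi(p)=\vartheta$ and $\varpi(p^2)=2\vartheta^2$. So it majorizes the left side.

Localize $a_i\sim A_i$ and separate $\phi$ by Mellin inversion. The sum is then
$$\ll\sum_{A_1A_2A_3A_4\asymp X}\prod_im(A_i)\,\|F_1\|_{(A_1,A_2)}\|F_2\|_{(A_3,A_4)}\|F_1\|_{(A_1,A_3)}\|F_2\|_{(A_2,A_4)}.$$
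Cauchy--Schwarz, applied to the first two and the last two norms, finishes the proof.
\end{proof}

\subsection{Pseudorandomness of the majorant}
Let $\alpha_a,\beta_b$ be sequences on a box, and put $\alpha^{(r)}_a=\alpha_a\one_{r\mid a}$. Suppose that
\begin{equation}\label{eq:F}
F(d)=\sumf_{n\asymp N}\frac{\gamma_n\chi_d(n)}{\sqrt n}.
\end{equation}
Detect $(a,b)=1$ by M\"obius inversion, and apply Cauchy--Schwarz in $n$ and Theorem \ref{thm:LS}. This gives
\begin{equation}\label{eq:bil}
\sum_{(a,b)=1}\alpha_a\beta_bF(ab)\ll\max_n|\gamma_n|\sum_r\|\alpha^{(r)}\|\|\beta^{(r)}\|\Big(\sqrt{N+A+B}+\frac1r\sqrt{\frac XN}\Big).
\end{equation}
We call a box \emph{degenerate} if $\min(A,B)<z_0$.

\begin{lemma}\label{lem:middle}
Let $F$ be as in \eqref{eq:F}, with $z_0\ll N\ll X/z_0$ and $\gamma_n\ll|\lambda(n)|$. Then $\|F\|_\BB$ is negligible for every non-degenerate box.
\end{lemma}
\begin{proof}
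By \eqref{eq:HT} with $\phi=\lambda^4$ and Theorem \ref{thm:LS}, the terms with $|\gamma_n|>z_0^{1/4}$ are negligible in $L^2(\BB)$. The remaining terms have $L^2(\BB)$-norm $\ll\LL^C$. Since $\sum_r\|\alpha^{(r)}\|^2=\sum_a2^{\omega(a)}|\alpha_a|^2$ and $2\vartheta\le1$, \eqref{eq:bil} shows that their operator norm is $\ll\LL^Cz_0^{-1/4}$.
\end{proof}

\begin{lemma}\label{lem:Zbox}
On each non-degenerate box, $Z\le e^{CK}(1+\mathsf N)$ for a real kernel $\mathsf N$ with $\|\mathsf N\|_\BB$ negligible. The degenerate boxes contribute at most $e^{CK}\LL^{-1/16}$ to $\|Z\|_X^2$. In particular, $\|Z\|_X\le e^{CK}$.
\end{lemma}
\begin{proof}
Write $\tilde w=e^{-\kappa^2I/2}\sum_mw_m\chi_d(m)$. Here $m\le X^{1/2}$, all prime factors of $m$ lie in $(y_I,y_0]$, and $|w_m|\le\prod_{p^j\|m}|\kappa u_p|^j/j!$. The square values of $m$ contribute at most $e^{-\kappa^2I/2}\prod_p\cosh(\kappa u_p)\ll1$.

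Otherwise write $m=nk^2$, with $n>z_0$ squarefree. Then $|w_m|\le|\lambda(n)|n^{-1/2}w'_k$, where $\sum_kw'_k\ll\LL$. For each $k$ and each dyadic range of $n$ we apply Lemma \ref{lem:middle}. Adding the majorants for $[X,2X)$ and $[2X,4X)$ gives the first claim.

On degenerate boxes we use the $L^2$-norm. Their contribution is
$$\ll\frac1{X\LL^{s-1}}\sum_{X\le d<4X}s^{\omega(d)}Z(d)\cdot2^{-\omega(d)}Z(d)\cdot\#\{a\mid d:a<2z_0\}.$$
By Proposition \ref{prop:Z}(i),(ii), this is at most $e^{CK}\LL^{\kappa^2/2-s\log2+4\eps}$. In both cases $\kappa^2/2-s\log2<-0.065$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pos}}
We use case (I). For $D\in\DD$ put
$$r(D):=2^{-\omega(D)}\sum_{\substack{d_1d_2=D\\d_1,d_2\ge X^{1/3}}}Z(d_1)Z(d_2).$$
Summing Proposition \ref{prop:Z}(iv) over $X_1X_2=X$ gives $\sum_{X\le D<4X}r(D)\gg X$. Lemmas \ref{lem:cycle} and \ref{lem:Zbox}, with $\vartheta=\frac14$, give
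$$\sum_{X\le D<4X}r(D)^2\ll X\sum_{X_1X_2\asymp X}(\log2X_1\log2X_2)^{-1/2}\ll X.$$
By Cauchy--Schwarz, $r(D)\gg1$ for $\gg X$ values of $D$.

By Proposition \ref{prop:Z}(ii), each term of $r(D)$ is $\ll\LL^{9/16-\log2+6\eps}=o(\LL^{-1/8})$. Each non-zero term gives a genus character with $L(d_1)L(d_2)\ne0$. The statement about periods follows from \eqref{eq:popa}. \qed

\section{A bilinear estimate for central values}\label{sec:bilinear}

From now on we use case (II), so $s=1$ and $\vartheta=\frac12$. Call a box \emph{large} if $\min(A,B)\ge\exp(\LL^{1-\eps})$. The other boxes have total probability $\ll\LL^{-\eps/2}$.

In the following definitions, the boxes which are not large contribute zero. We write $\|F\|_p$ for the $L^p$-norm over boxes and pairs, and put
$$[F_1,\dots,F_4]:=\E_\BB[F_1,\dots,F_4]_\BB,\qquad \|F\|_\square^4:=\E_\BB\|F\|_\BB^4,$$
$$\|F\|_\cut:=\E_\BB\sup_{|\alpha|,|\beta|\le1}|\E_{a,b}\,\alpha(a)\beta(b)F(a,b)|.$$
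The letter $\delta$ denotes positive constants which depend only on $\eps$.

\subsection{The critical ranges}

\begin{proposition}\label{prop:cut}
Let $|\Re z|\le2$. If $\LL^{1/2}\ll N\le z_0$ or $N\ge X/z_0$, then
$$\|S_{N,z}\|_\cut\ll\LL^{-\delta}(1+N/X).$$
\end{proposition}
\begin{proof}
By \eqref{eq:SN} and \eqref{eq:push}, $\|S_{N,z}\|_2^2\ll1+N/X$. So we may assume that $N\le X\LL$.

In a large box, the probability that $\omega(a)$ or $\omega(b)$ is below $(\frac12-\eps)\ell$ is $\ll\LL^{-\delta}$. This follows from \eqref{eq:HT} with $\phi(p)=\frac12e^{-\eps}$. By Cauchy--Schwarz we may discard these $a$ and $b$. We then absorb the masses into the test functions. Thus it suffices to treat sequences with
$$|\alpha_a|\le\min(2^{-\omega(a)},\Lambda),\quad |\beta_b|\le\min(2^{-\omega(b)},\Lambda),\qquad \Lambda:=\LL^{-(1/2-\eps)\log2},$$
the bilinear form being divided by $m(A)m(B)$. Since $m(A)m(B)\gg X/\LL$ and $(1-\log2)/2<0.1535$,
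\begin{equation}\label{eq:loss}
\Lambda\sqrt{\frac X{m(A)m(B)}}\ll\LL^{0.154}.
\end{equation}

Suppose first that $N\le z_0$. We have $\sum_rr^{-1}\|\alpha^{(r)}\|^2\ll\ell\Lambda m(A)$. So \eqref{eq:bil} gives the bound $\ell N^{1/9-1/2}\LL^{0.154}\ll\LL^{-1/30}$, up to a negligible term. From now on let $N\ge X/z_0$.

\emph{Step 1: restriction to a sparse set of $n$.}
Put $z_1=\exp(\LL^{1-2\eps})$. For $\lambda^\flat(n)\ne0$ define
$$\Upsilon_0(n):=\prod_{p\mid n,\ z_0<p\le z_1}\lambda(p)^2,\qquad q(n):=\LL^{0.16}\frac{|\lambda(n)|}{\Upsilon_0(n)}.$$
Let $t=1/100$. The fourth derivative of $x^{1-t}$ is negative, so for $x\ge0$,
$$x^{1-t}\le1+(1-t)(x-1)-\frac{t(1-t)}2(x-1)^2+\frac{t(1-t^2)}6(x-1)^3 .$$
Take $x=\lambda(p)^2$. By \eqref{eq:mertens}, the mean values of $x-1$, $(x-1)^2$ and $(x-1)^3$ over primes are $0$, $1$ and $1$. So the mean of $x^{1-t}$ is at most $1-t(1-t)(2-t)/6<1-0.328t$. The primes outside $(z_0,z_1]$ cost a factor $\LL^{O(\eps)}$ in \eqref{eq:HT}. We obtain
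\begin{equation}\label{eq:sparse}
\sum_{n\le2N}\lambda^\flat(n)^2q(n)^{2t}\ll N\LL^{0.32t-0.328t+O(\eps)}\ll N\LL^{-\delta}.
\end{equation}

Now $q/(1+q)\le q^t$. Also, the $n$ with $\omega(n)>\ell^2$ carry a negligible proportion of $\sum\lambda^\flat(n)^2$. By \eqref{eq:sparse} and Theorem \ref{thm:LS}, we may therefore replace $S_{N,z}$ by $\sum_nc_n\chi_d(n)$, with an acceptable error in $L^2$, where
$$c_n:=\frac{\lambda^\flat(n)}{\sqrt n}\Big(\frac nN\Big)^{-z}G\Big(\frac nN\Big)\frac{\one_{\omega(n)\le\ell^2}}{1+q(n)}.$$
These coefficients satisfy $c_n\ll\LL^{-0.16}N^{-1/2}\Upsilon(n)$, with
$$\Upsilon(n):=\Big(\sumf_{e\mid n,\ \omega(e)\le\ell^2}\ \prod_{p\mid e}\one_{z_0<p\le z_1}(|\lambda(p)|-1)\Big)^2 .$$
Indeed, $\Upsilon(n)=\Upsilon_0(n)$ when $\omega(n)\le\ell^2$.

The function $\Upsilon$ satisfies the hypotheses of Proposition \ref{prop:WLS} with $R=z_1^{2\ell^2}$, because Rankin's trick gives
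$$\sum_e\frac{\upsilon_e}e=\prod_{z_0<p\le z_1}\Big(1+\frac{\lambda(p)^2-1}p\Big)+O(2^{-\ell^2}\LL^C)\ll1.$$
In a large box we have $\max(A,B)R^2\le N/2$.

\emph{Step 2: the weighted large sieve.}
We extend the kernel to all pairs as $\sum_nc_n\chi_a(n)\chi_b(n)$. We relax the condition $(a,b)=1$ to the condition that $(a,b)$ has no prime factor $\le z_0$, and detect this by M\"obius inversion. By Cauchy--Schwarz and Proposition \ref{prop:WLS}, the relaxed bilinear form is
$$\ll\LL^{-0.16}\sqrt N\sum_{p\mid r\Rightarrow p\le z_0}\|\alpha^{(r)}\|\|\beta^{(r)}\|\ll\LL^{-0.16}\sqrt N\,\ell^C\Lambda\sqrt{m(A)m(B)}.$$
The last step uses \eqref{eq:HT}. By \eqref{eq:loss}, after normalization this is $\ll\LL^{-0.005}\sqrt{N/X}$.

\emph{Step 3: large common factors.}
It remains to bound the added pairs, which have $r=(a,b)>z_0$. Put $d=ab/r^2$ and $X'=X/r^2$. Given $r$ and $d$, there are at most $2^{\omega(d)}$ pairs, each of mass $4^{-\omega(r)}2^{-\omega(d)}$. Summed over all boxes, their contribution is therefore
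\begin{equation}\label{eq:gcd}
\ll\frac1X\sumf_{z_0<r\le2\sqrt X}4^{-\omega(r)}\Sigma_r,\qquad \Sigma_r:=\sumf_{\substack{X'\le d<4X'\\ d\text{ odd}}}\Big|\sum_{(n,r)=1}c_n\chi_d(n)\Big|.
\end{equation}
By Theorem \ref{thm:LS}, any coefficient vector $c'$ supported on squarefree $n\asymp N$ contributes $\ll\sqrt{X'(X+N)}\|c'\|$ to $\Sigma_r$. This suffices when $X'<z_0$, since those $r$ satisfy $\sum^\flat4^{-\omega(r)}/r\ll\ell^2\LL^{-3/4}$.

Let $X'\ge z_0$. Write $n=n_1n_2$, where $n_1$ collects the prime factors up to $z_2=N^{1/(2\ell^2)}$. On the support of $c$ we have $n_1\le\sqrt N$. If $n_1<z_0$, then $n$ has no prime factor in $[z_0,z_2]$. By \eqref{eq:HT}, these terms have $\|c'\|\ll\ell^2\LL^{-1/2}$.

In the terms with $z_0\le n_1\le\sqrt N$ we drop the condition on $\omega(n)$, at negligible cost, and localize $n_i\sim N_i$. We separate the variables by Mellin inversion of $G$ and by
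$$\frac1{1+q}=\frac1{2\pi i}\int_{(1/2)}\frac\pi{\sin\pi w}q^{-w}dw .$$
Up to a bounded constant, $\lambda^\flat(n)q(n)^{-w}$ is multiplicative, with modulus at most $1+\lambda(p)^2$ at primes. So by Cauchy--Schwarz in $d$ and Theorem \ref{thm:LS}, each dyadic piece contributes
$$\ll\LL^C(X'+N_1)^{1/2}(X'+N_2)^{1/2}\ll\LL^Cz_0^{-1/2}\sqrt{X'(X+N)}.$$
Thus $\Sigma_r\ll\ell^2\LL^{-1/2}\sqrt{X'(X+N)}$. Since $\sum^\flat_{r\le X}4^{-\omega(r)}/r\ll\LL^{1/4}$, the quantity \eqref{eq:gcd} is $\ll\ell^2\LL^{-1/4}\sqrt{1+N/X}$.
\end{proof}

\subsection{Quasirandomness}
Let $N_0$ and $B_0$ satisfy
\begin{equation}\label{eq:N0B0}
\LL^{1/2}\ll N_0\ll\LL,\qquad \LL^{\eta^2}\ll B_0\ll\LL^{2\eta^2}.
\end{equation}
On $\DD$ define
$$\Lsm:=2H_0\sum_{N\le N_0}S_{N,0},\qquad \Lbd:=\Lsm\one_{|\Lsm|\le B_0}.$$
The sum over $N\le N_0$ has length $O(\LL)$. So its $2k$-th moment over $d\asymp X$ agrees with that of the random model up to $o(1)$, and is $\ll_k\prod_{p\le2N_0}\E(1+|u_p|\x(p))^{2k}\ll_k\ell^{O_k(1)}$. Taking $k$ large, we get
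\begin{equation}\label{eq:bd}
\sum_{X\le d<4X}\Lsm(d)^2\ll X\ell^C,\qquad \sum_{X\le d<4X}(\Lsm(d)-\Lbd(d))^2\ll_\eta X\LL^{-2}.
\end{equation}

\begin{lemma}\label{lem:split}
On large boxes, $L-\Lbd=F_1+F_2$ with real kernels satisfying $\|F_1\|_\square+\|F_2\|_1\ll\LL^{-\delta}$ and $\|F_2\|_2\ll\ell^C$.
\end{lemma}
\begin{proof}
Insert Lemma \ref{lem:H} in \eqref{eq:afe}. For $N\le N_0$, move the contour to $\Re z=-\frac1{20}$. These terms give $\Lsm+O(X^{-1/50})$. For $N_0<N<X$, move it to $\Re z=-1/\ell$, keeping the residue at $0$. By Lemma \ref{lem:H}, the factor $H_z(ab)(ab/X)^z$ costs at most $\ell^C(1+|z|)^C$ in each of our norms.

By Lemma \ref{lem:middle}, the terms with $z_0<N<X/z_0$ are negligible in $\|\cdot\|_\square$. Let $F$ be the sum of all other contributions to $L-\Lbd$. By \eqref{eq:SN}, \eqref{eq:bd} and Proposition \ref{prop:cut},
$$\|F\|_2\ll\ell^C,\qquad \|F\|_\cut\ll\LL^{-\delta_0}$$
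for some $\delta_0=\delta_0(\eps)>0$.

Put $R=\LL^{\delta_0/10}$. In each box, call a row or column \emph{heavy} if its $L^2$-norm exceeds $R$. Let $F_2$ be the restriction of $F$ to the union of the heavy rows and columns. Then $\|F_2\|_1\le2\|F\|_2^2/R$.

Let $\varsigma$ be the operator norm of $F-F_2$ in a given box. Its top normalized singular vectors are bounded pointwise by $R/\varsigma$. Moreover $F-F_2$ is the restriction of $F$ to a product set. Hence $\varsigma^3$ is at most $R^2$ times the cut norm of $F$ in that box. Since $\|F-F_2\|_\BB^4\le\varsigma^2R^2$, Jensen's inequality gives
$$\|F-F_2\|_\square^4\le R^{10/3}\|F\|_\cut^{2/3}\ll\LL^{-\delta_0/3}.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:quasi}
If $\eta$ is sufficiently small in terms of $\eps$, then $\|Z-\Lbd\|_X\ll\LL^{-\eps\eta/8}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:Zbox}, the boxes which are not large contribute $\ll\LL^{C\eta-\eps/2}$ to the square of the norm. It remains to bound $\|Z-\Lbd\|_\square$.

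Let $F$ be $Z$ or $\Lbd$. Then $|F|\le\LL^{C\eta}(1+\mathsf N)$, where $\mathsf N$ is either as in Lemma \ref{lem:Zbox} or zero. With $F_1,F_2$ from Lemma \ref{lem:split},
\begin{equation}\label{eq:dual}
|[L-\Lbd,F,F,F]|\ll\LL^{C\eta}\big(\|F_1\|_\square+[|F_2|,1+\mathsf N,1+\mathsf N,1+\mathsf N]\big)\ll\LL^{C\eta-\delta}.
\end{equation}
Here the last bracket equals $\|F_2\|_1$ up to a negligible error.

Put $\tau=\LL^{-\eps\eta/2}$. Since $0\le Z\le L$, we have $\|Z\|_\square^4\le[L,Z,Z,Z]$. By \eqref{eq:dual} and Young's inequality, this gives
$$\|Z\|_\square^4\le\|\Lbd\|_\square^4+O(\tau).$$
Next, Proposition \ref{prop:Z}(iii) gives $|[L-Z,\Lbd,\Lbd,\Lbd]|\le B_0^3\|L-Z\|_1\ll\tau$. Together with \eqref{eq:dual}, this shows that
$$[\tfrac12(Z+\Lbd),\Lbd,\Lbd,\Lbd]=\|\Lbd\|_\square^4+O(\tau).$$
By Young's inequality again, $\|\frac12(Z+\Lbd)\|_\square^4\ge\|\Lbd\|_\square^4-O(\tau)$.

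Finally, expanding by multilinearity gives Clarkson's inequality
$$\|\tfrac12(Z-\Lbd)\|_\square^4+\|\tfrac12(Z+\Lbd)\|_\square^4\le\tfrac12\big(\|Z\|_\square^4+\|\Lbd\|_\square^4\big).$$
Hence $\|Z-\Lbd\|_\square^4\ll\tau$.
\end{proof}

\section{The first moment over genus characters}\label{sec:moment}

It suffices to treat one dyadic range $D\sim X$ at a time. Let $\PP$ be the probability measure on $\DD\cap[X,2X)$ proportional to $|\Xi_D|$, and let $\E$ now denote its expectation. The total mass is $\asymp X\LL$, and $|\Xi_D|\asymp\mathfrak g(D)$. For a function $F$ on $\DD$ put
$$\mathrm{Av}_D(F):=\frac{(F*F)(D)}{|\Xi_D|},$$
so that $\mathcal M_f(D)=\mathrm{Av}_D(L)$.

\subsection{Reduction to a short sum}
Take $N_0=\LL^{1/2}$ and $B_0=\LL^{\eta^2}$. These satisfy \eqref{eq:N0B0} at every scale $X_1\ll X$ with $\log X_1\ge\LL^{1/2}$. The smaller scales form a proportion $O(\LL^{-1/2})$ of all scales.

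\begin{lemma}\label{lem:reduce}
We have $\E|\mathrm{Av}_D(L)-\mathrm{Av}_D(Z)|\to0$ and $\E|\mathrm{Av}_D(Z)-\mathrm{Av}_D(\Lsm)|\to0$.
\end{lemma}
\begin{proof}
By \eqref{eq:first}, $\sum_{d\le x}L(d)\ll x$. So Proposition \ref{prop:Z}(iii) bounds the first expectation by
$$\frac C{X\LL}\sum_{d_1d_2\sim X}(L(d_1)-Z(d_1))L(d_2)\ll\LL^{-\eps\eta}.$$
In the same way, \eqref{eq:bd} gives $\E|\mathrm{Av}_D(\Lsm)-\mathrm{Av}_D(\Lbd)|\to0$. At the small scales we use here the trivial bound $\Lsm\ll\ell^C\LL^{1/4}$.

Finally, $Z*Z-\Lbd*\Lbd=(Z-\Lbd)*(Z+\Lbd)$, and we apply Lemma \ref{lem:cycle}. At all scales both norms are $\ll\LL^{C\eta}$. If neither scale is small, Proposition \ref{prop:quasi} gives $\|Z-\Lbd\|_{X_1}\ll\LL^{-\eps\eta/16}$ and $\|Z+\Lbd\|_{X_2}\ll B_0$. Therefore
$$\E|\mathrm{Av}_D(Z)-\mathrm{Av}_D(\Lbd)|^2\ll\LL^{C\eta-1/2}+\LL^{2\eta^2-\eps\eta/8},$$
which tends to $0$ if $\eta$ is small.
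\end{proof}

\subsection{Proof of Theorems \ref{thm:all} and \ref{thm:moment} for odd discriminants}
Expand the products in Lemma \ref{lem:H}, using $\chi_d(p)^3=\chi_d(p)$. We obtain
$$\Lsm(d)=2\zeta_f(0)\rho_0(d)\sum_m\beta_X(m)\chi_d(m),\qquad
\prod_{p\le\xi}E_p(\chi_d(p))=\zeta_f^\xi\rho^\xi(d)\sum_m\beta^\xi(m)\chi_d(m).$$
Here $\zeta_f^\xi$ and $\rho^\xi$ are the partial products over $p\le\xi$, and $m=nk^2$ with $nk$ squarefree. The sequences $\beta_X$ and $\beta^\xi$ have the same pointwise limit as $X,\xi\to\infty$. Both are $O(n^{-1/3}k^{-11/10})$ uniformly. Moreover
\begin{equation}\label{eq:l1}
\sum_m|\beta_X(m)|m^{1/20}\ll N_0^{11/20}\le\LL^{1/3}.
\end{equation}

Detecting the congruence modulo $4$ gives
$$\sum_{(d_1,d_2)\in\Xi_D}\chi_{d_1}(m)\chi_{d_2}(m')=\frac12\sum_\pm\prod_{p\mid D}\Big(\leg mp+\leg{\pm m'}p\Big).$$
The product vanishes if the character $\psi=\leg{\pm mm'}\cdot$ takes the value $-1$ at some $p\mid D$. Suppose that $\psi$ is non-principal. Then $\exp\sum_{p\le2X}\psi(p)/p\asymp|L(\psi,1+1/\LL)|\ll\log4mm'$. By \eqref{eq:HT}, the probability that no such $p$ exists is $\ll(\log4mm')^2/\LL$.

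By \eqref{eq:l1}, these exceptional events contribute $O(\LL^{-1/3})$ in mean. Outside them, $|\Xi_D|=2^{\omega(D)-1}$, and only the terms with $mm'$ a square survive. Hence
$$\E\big|\mathrm{Av}_D(\Lsm)-4\zeta_f(0)^2\rho_0(D)\mathcal R_D(\beta_X)\big|\to0,$$
where
$$\mathcal R_D(\beta):=\sum_{k,k'}\prod_{p\mid D}\frac{\one_{p\nmid k}+\one_{p\nmid k'}}2\sumf_n\beta(nk^2)\beta(nk'^2)\chi_D(n).$$
Comparing Euler factors shows that $\mathfrak M_\xi(D)=4(\zeta_f^\xi)^2\rho^\xi(D)\mathcal R_D(\beta^\xi)$.

Applying Theorem \ref{thm:LS} to the larger of $d_1,d_2$, we have
\begin{equation}\label{eq:orth}
\E\Big|\sumf_{n\sim N}c_n\chi_D(n)\Big|^2\ll\sum_n|c_n|^2\qquad(N\le\sqrt X).
\end{equation}
The terms of $\mathcal R_D(\beta_X)$ with $n>\sqrt X$ are negligible, by \eqref{eq:l1}. For smaller $N$, the terms with given $k,k'$ and $n\sim N$ have mean size $\ll N^{-1/6}(kk')^{-11/10}$. By dominated convergence,
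$$\lim_{\xi\to\infty}\limsup_{X\to\infty}\E|\mathcal R_D(\beta_X)-\mathcal R_D(\beta^\xi)|=0,$$
and both quantities are bounded in mean.

Also $\zeta_f^\xi\to\zeta_f(0)$. Since $\PP(p\mid D)\ll1/p$, the quantity $\log\rho_0(D)$ is bounded in mean, and $\log\rho^\xi(D)$ tends to it in mean, uniformly in $X$. With Lemma \ref{lem:reduce}, this proves the asymptotic formula of Theorem \ref{thm:moment}.

Next, expanding the Euler factors gives
$$\log\mathfrak M_\xi(D)=\sum_{p\le\xi}u_p^2\chi_D(p)+O\Big(1+\sum_{p\mid D}\frac{|\lambda(p^2)|}p\Big).$$
By \eqref{eq:orth}, $\limsup_X\E|\log\mathfrak M_\xi(D)|$ is bounded uniformly in $\xi$. So $h(X)^{-1}\le\mathcal M_f(D)\le h(X)$ with probability tending to $1$, for every $h\to\infty$. By \eqref{eq:popa} and Plancherel's formula on the genus group,
$$D^{-1/2}\sum_G|\mathcal P_f(G)|^2=\frac{|\Xi_D|}{2c_f^+\mathfrak g(D)}\mathcal M_f(D)\asymp\mathcal M_f(D).$$
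This proves Theorem \ref{thm:all}.

Finally, with probability tending to $1$ we have $\mathrm{Av}_D(Z)\ge1/\ell$ and $\omega(D)\ge(2-\eps)\ell$. Each product $Z(d_1)Z(d_2)$ is at most $\LL^{1+2\eps+C\eta}$. So at least $\LL^{\log4-1-4\eps-C\eta}$ of these products are non-zero. Since $\log4-1>\frac13$, this gives the last assertion of Theorem \ref{thm:moment}. \qed

\subsection{Even discriminants}\label{sec:even}
An even positive fundamental discriminant can be written uniquely as $|d_*|d$. Here $d_*\in\{-4,8,-8\}$, and $d$ lies in the set $\DD_*$ of positive squarefree integers congruent to $\mathrm{sgn}(d_*)$ modulo $4$. Its character is $\chi_{d_*}(n)\leg nd$.

Fix $d_*$. In Sections \ref{sec:background}--\ref{sec:bilinear}, replace $\DD$ by $\DD_*$, $\lambda(n)$ by $\lambda(n)\chi_{d_*}(n)$, $\gamma(z)$ by $|d_*|^z\gamma(z)$, and the Euler factor at $2$ by $1$. For odd $p$, the numbers $\lambda(p)^2$ and $\lambda(p^2)$ are unchanged. In Lemma \ref{lem:poisson}, the twist and quadratic reciprocity introduce only a character of $n$ modulo $8$, which the proof already allows. So Propositions \ref{prop:Z} and \ref{prop:quasi} hold for this family.

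The genus characters of $D=|d_*|D'$ with $\chi(J)=1$ correspond to the factorizations $D'=d_1d_2$ with $d_1\in\DD_*$ and $d_2\in\DD$. Mark the objects of the new family by a star. The proof of Lemma \ref{lem:reduce} applies to the decomposition
$$Z_**Z-\Lbd_**\Lbd=(Z_*-\Lbd_*)*Z+\Lbd_**(Z-\Lbd).$$
In the evaluation of the main term, the first coefficient sequence acquires the factor $\chi_{d_*}(m)$. This turns $\leg n{D'}$ into $\chi_D(n)$. The factor at $2$ becomes $\frac12(E_2(1)+E_2(-1))$, in agreement with the definition of $\mathfrak M_\xi(D)$. The rest of the argument is unchanged, and this completes the proofs of Theorems \ref{thm:all} and \ref{thm:moment}.

\end{document}
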